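\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bPhi}{\mathbf{\Phi}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim*}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Uniqueness of stable self-similar blow-up\\ for three-dimensional wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wave maps from $\R^{1+3}$ to $S^3$ possess an explicit self-similar solution, which is known to be stable and is conjectured to govern generic blow-up. We prove that it is the only stable self-similar solution, with no assumption on symmetry or size: every other smooth profile is neither mode stable nor linearly stable. At the nonlinear level we show that, outside a meagre set of smooth initial data, every singularity that approaches a self-similar profile at a power rate approaches the explicit one. We also construct a profile for every rational map of the two-sphere, so the competing profiles form families of arbitrarily large dimension. The proof rests on an inequality, valid for any target, that bounds the number of growing modes from below by the Morse index of the harmonic sphere which the profile traces out on the light cone.
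\end{abstract}

\section{Introduction}
A wave map from Minkowski space $\R^{1+3}$ to a Riemannian manifold $M$ is a solution of $D^\mu\partial_\mu u=0$, where $D$ is the connection induced on $u^*TM$. For the target $S^3\subset\R^4$ the equation reads
\begin{equation}\label{eq:wm}
\partial_t^2u-\Delta u=(|\nabla u|^2-|\partial_tu|^2)\,u .
\end{equation}
It is energy-supercritical, and smooth solutions may become singular in finite time.

\subsection{Self-similar blow-up}
Let $B\subset\R^3$ be the open unit ball. A \emph{profile} is a non-constant map $\Phi\in C^\infty(\overline B;M)$ such that $\Phi(x/(1-t))$ is a wave map in the backward light cone of $(1,0)$. The basic example for $M=S^3$, due to Shatah~\cite{Sh} and Turok--Spergel~\cite{TS}, is
\[
\Phi_0(y)=\frac{(2y,\,1-|y|^2)}{1+|y|^2}.
\]
Bizo\'n, Chmaj and Tabor~\cite{BCT} conjectured from simulations that $\Phi_0$ governs generic blow-up. Weissenbacher, Koch and Donninger~\cite{WKD} proved its mode stability under arbitrary perturbations, and Donninger and Moscatelli~\cite{DM1} proved its nonlinear stability. These theorems concern a neighbourhood of $\Phi_0$. They leave open whether another profile is stable as well, in which case blow-up would not be universal. We show that there is no such profile.

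\subsection{Self-similar coordinates}
Set $\tau=-\log(1-t)$, $y=x/(1-t)$, $r=|y|$, $\omega=y/r$ and $a^{ij}=\delta^{ij}-y^iy^j$. Repeated indices are summed. The profile equation is
\begin{equation}\label{eq:profile}
a^{ij}D_i\partial_j\Phi-2y\cdot\nabla\Phi=0 .
\end{equation}
The linearised equation for a section $\xi$ of $\Phi^*TM$ is
\begin{equation}\label{eq:lin}
\partial_\tau^2\xi+\partial_\tau\xi+2y\cdot D\partial_\tau\xi+H_0\xi=0,
\end{equation}
where, with $\mathrm{Rm}$ the curvature tensor of $M$,
\begin{equation}\label{eq:H}
H_\lambda=-a^{ij}D_iD_j+2(\lambda+1)\,y\cdot D+\lambda(\lambda+1)-\mathcal R,\qquad
\mathcal R\Psi=a^{ij}\,\mathrm{Rm}(\Psi,\partial_i\Phi)\partial_j\Phi .
\end{equation}
Thus $e^{\lambda\tau}\Psi$ solves \eqref{eq:lin} exactly when $H_\lambda\Psi=0$. A non-zero solution $\Psi$ that is smooth on $\overline B$ is a \emph{mode} with growth rate $\lambda$. Kernels of $H_\lambda$ are always taken among such smooth sections.

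\subsection{Symmetries}
Lorentz transformations fixing the blow-up point act on $\overline B$ by projective maps, and on $S^2=\partial B$ by M\"obius maps. Two profiles are \emph{equivalent} if they differ by such a transformation and an isometry of $M$. These symmetries generate modes with $\lambda=0$, spanning at most $12$ dimensions when $M=S^3$. Space-time translations generate the modes $y\cdot\nabla\Phi$ and $\partial_i\Phi$ with $\lambda=1$. Their linear combinations are the \emph{translation modes}.

\subsection{Main results}
\begin{definition}
A profile is \emph{mode stable} if all modes with $\operatorname{Re}\lambda\ge0$ are generated by symmetries. It is \emph{linearly stable} if every smooth solution of \eqref{eq:lin} on $[0,\infty)\times\overline B$ becomes bounded after subtracting $e^\tau\Psi$ for some translation mode $\Psi$.
\end{definition}

By \cite{WKD,DM1}, $\Phi_0$ has both properties. We call $\gamma=\Phi|_{S^2}$ the \emph{trace} of $\Phi$. It is always a non-constant harmonic map. For $M=S^3$ it is therefore a rational map onto an equator, whose degree $k\ge1$ we call the \emph{degree} of $\Phi$.

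\begin{theorem}\label{thm:main}
Up to equivalence, $\Phi_0$ is the only mode stable profile and the only linearly stable profile with values in $S^3$. More precisely, every other profile satisfies one of the following.
\begin{enumerate}
\item[(A)] It has a mode with real growth rate $\lambda>0$ that is not generated by a translation.
\item[(B)] It has degree two, it has a mode with $\lambda=0$ that is not generated by a symmetry, and \eqref{eq:lin} has a smooth solution $\tau K(y)+K_1(y)$ with $K\neq0$.
\end{enumerate}
\end{theorem}

We call a profile \emph{exceptional} if it satisfies (B) but not (A).

Let $\cD=C^\infty(\R^3;TS^3)$ be the space of initial data for \eqref{eq:wm}, with the topology of locally uniform convergence of all derivatives. It is a complete separable metric space. Suppose that a solution is smooth on the cone $\{0\le t<T,\ |x-X|\le T-t\}$, and put
\begin{equation}\label{eq:U}
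U(\tau,y)=\big(u,\;Te^{-\tau}\partial_tu\big)(T-Te^{-\tau},\,X+Te^{-\tau}y).
\end{equation}
We say that $u$ \emph{blows up with profile $\Phi$} at $(T,X)$ if $U(\tau)\to\bPhi:=(\Phi,y\cdot\nabla\Phi)$ in $C^2\times C^1(\overline B)$. It does so \emph{at a power rate} if the difference is $O(e^{-\varepsilon\tau})=O((T-t)^\varepsilon)$ for some $\varepsilon>0$.

\begin{theorem}\label{thm:generic}
There is a meagre set $\mathcal M\subset\cD$ with the following property. If a solution with data outside $\mathcal M$ blows up at some point with profile $\Phi$ at a power rate, then $\Phi$ is equivalent to $\Phi_0$. If no rate is assumed, then $\Phi$ is equivalent to $\Phi_0$ or exceptional.
\end{theorem}

Both theorems come from an inequality that holds for every target. Let $\ind\gamma$ be the Morse index of $\gamma$ for the Dirichlet energy, and let
\[
N(\Phi)=\sum_{\lambda\in(0,\infty)}\dim\ker H_\lambda .
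\]

\begin{theorem}\label{thm:index}
Let $\Phi$ be a profile with values in any Riemannian manifold. Then $N(\Phi)\ge\ind\gamma+1$. If $\ker H_2=0$ and \eqref{eq:lin} has no smooth solution $\tau K+K_1$ with $K\ne0$, then
\[
N(\Phi)\ge\ind\gamma+3 .
\]
In particular, the trace of a linearly stable profile has index at most one, and no profile with values in $S^n$, $n\ge4$, is linearly stable.
\end{theorem}

The second inequality is an equality for $\Phi_0$. Our last result shows that every degree occurs in Theorem~\ref{thm:main}, in a family with $4k+5$ parameters.

\begin{theorem}\label{thm:exist}
Every non-constant harmonic map $S^2\to S^3$ is the trace of a profile.
\end{theorem}

\begin{remark}
An arbitrary profile has no formula and no symmetry, so variables cannot be separated. Three observations replace this step.
\begin{itemize}
\item For each real $\lambda>0$, the operator $H_\lambda$ is self-adjoint for the weight $(1-r^2)^{\lambda-1}$. Each of its negative eigenvalues forces a mode with a larger growth rate.
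\item As $\lambda\to0$ the weight concentrates on the light cone, and the quadratic form of $H_\lambda$ reduces to the second variation of $\gamma$. This is where three space dimensions are used.
\item At the next order in $\lambda$, the quadratic form on the Lorentz algebra changes sign under the complex structure of $\mathrm{sl}(2,\mathbb C)$. This produces the term $+3$.
\end{itemize}
\end{remark}

\begin{remark}
We do not prove that every singularity is asymptotically self-similar. That part of the conjecture in \cite{BCT} remains open. We also do not know whether exceptional profiles exist. They are the only reason for the rate in Theorem~\ref{thm:generic}.
\end{remark}

\subsection{Related work}
\subsubsection{The co-rotational case}
For co-rotational perturbations, the stability of $\Phi_0$ was established in \cite{Don,DSA,CDX,CDG}. Bizo\'n~\cite{Biz} constructed infinitely many further co-rotational profiles and obtained their instability by Sturm oscillation. We use a version of his argument in Section~\ref{sec:one}. The role of the equator for equivariant profiles was analysed by Germain~\cite{Ger}.

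\subsubsection{Results without symmetry}
The mode stability theorem of \cite{WKD} was extended to higher dimensions in \cite{DM2}. The paper \cite{DM1} shows that, for an open set of data, the solution approaches a profile equivalent to $\Phi_0$ at a power rate. To our knowledge, no earlier work treats the stability of arbitrary non-equivariant profiles. Theorem~\ref{thm:main} is an analogue of the classification of stable shrinkers for mean curvature flow by Colding and Minicozzi~\cite{CM}. Their linearised problem is self-adjoint, whereas \eqref{eq:lin} is not.

\subsubsection{Methods}
Weights of the form $(1-r^2)^\alpha$ are familiar from the work of Merle and Zaag~\cite{MZ} on scalar wave equations. The idea that an operator on the conformal boundary carries information about real resonances comes from scattering theory on asymptotically hyperbolic manifolds; see Graham--Zworski~\cite{GZ}, Guillarmou--Qing~\cite{GQ} and Chang--Gonz\'alez~\cite{CG}. No result of these papers is needed below. The use of many derivatives to control the essential spectrum in Section~\ref{sec:generic} follows \cite{DM1}.

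\subsection{Overview}
Section~\ref{sec:trace} discusses the trace. Sections~\ref{sec:count} and~\ref{sec:zero} prove Theorem~\ref{thm:index}. Section~\ref{sec:one} treats degree one and completes the proof of Theorem~\ref{thm:main}. Theorems~\ref{thm:generic} and~\ref{thm:exist} are proved in Sections~\ref{sec:generic} and~\ref{sec:exist}.

\section{The trace on the light cone}\label{sec:trace}
Let $J$ denote the Jacobi operator of $\gamma$, so that $\ind\gamma$ is the number of its negative eigenvalues.

\begin{lemma}\label{lem:trace}
The trace $\gamma$ is a non-constant, weakly conformal harmonic map. For every smooth section $\Psi$,
\begin{equation}\label{eq:bdry}
(H_0\Psi)|_{S^2}=J(\Psi|_{S^2}),\qquad H_0\big((1-r^2)\Psi\big)=(1-r^2)H_2\Psi .
\end{equation}
\end{lemma}
\begin{proof}
In polar coordinates,
\[
a^{ij}D_iD_j-2y\cdot D=(1-r^2)\big(D_r^2+\tfrac2rD_r\big)+r^{-2}\Delta^D_{S^2}.
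\]
The radial terms vanish at $r=1$. Hence \eqref{eq:profile} implies that $\gamma$ is harmonic, and the first identity holds. Harmonic maps from $S^2$ are weakly conformal. The second identity follows from the product rule, since
\[
a^{ij}\partial_i(1-r^2)=-2(1-r^2)y^j,\qquad(-a^{ij}\partial_i\partial_j+2y\cdot\nabla)(1-r^2)=6(1-r^2).
\]
Finally, the energy of the wave map in $\{|x|\le1-t\}$ is proportional to $1-t$. Equating its rate of decrease with the flux through the cone gives
\[
\int_B|\nabla\Phi|^2+|y\cdot\nabla\Phi|^2=\int_{S^2}|d\gamma|^2 .
\]
Thus $\gamma$ is not constant.
\end{proof}

We need three facts about non-constant harmonic maps $\gamma:S^2\to S^3$.
\begin{enumerate}
\item[(H1)] After an isometry of $S^3$, $\gamma$ is a holomorphic map of degree $k\ge1$ onto the equator $S^2\times\{0\}$. This is due to Almgren~\cite{Alm} and Calabi~\cite{Cal}.
\item[(H2)] $\dim\ker J\ge4k+5$. Indeed, the holomorphic sections of the degree $2k$ line bundle $\gamma^*TS^2$ are Jacobi fields, and they form a space of real dimension $4k+2$. The normal fields $\gamma^ie_4$, $i=1,2,3$, are three more.
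\item[(H3)] If $k\ge2$, then $\ind\gamma\ge k+1$. Indeed, on normal fields $J=-\Delta_{S^2}-|d\gamma|^2$, whose index is the number of Laplace eigenvalues in $[0,2)$ of the metric pulled back by $\gamma$. By a theorem of Ejiri~\cite{Ej}, restated in \cite{KNPP}, this number is at least $k+1$ for a harmonic sphere of area $4\pi k$ with $k\ge2$.
\end{enumerate}
The weaker bound $\ind\gamma\ge2$ for $k\ge2$ follows from Hersch's inequality $\lambda_1\cdot\mathrm{Area}\le8\pi$ \cite{Her}. It suffices for the first sentence of Theorem~\ref{thm:main}. Ejiri's theorem serves only to confine (B) to degree two.

\section{Counting real growth rates}\label{sec:count}
The target is arbitrary in this section and the next. For $\lambda>0$, the weight $w_\lambda=(1-r^2)^{\lambda-1}$ is integrable. We have $\partial_i(w_\lambda a^{ij})=-2(\lambda+1)w_\lambda y^j$, and $w_\lambda a^{ij}y_i=(1-r^2)^\lambda y^j$ vanishes on $S^2$. For smooth sections it follows that
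\begin{equation}\label{eq:Q}
\begin{aligned}
Q_\lambda(\Psi,\Psi')&:=\int_B\Big(a^{ij}\langle D_i\Psi,D_j\Psi'\rangle+\lambda(\lambda+1)\langle\Psi,\Psi'\rangle-\langle\mathcal R\Psi,\Psi'\rangle\Big)w_\lambda\,dy\\
&=\int_B\langle H_\lambda\Psi,\Psi'\rangle\,w_\lambda\,dy .
\end{aligned}
\end{equation}
This form is symmetric and bounded below in $L^2(w_\lambda)$. We use the same symbol for its closure, and write $Q_\lambda(\Psi)=Q_\lambda(\Psi,\Psi)$.

\begin{lemma}\label{lem:reg}
The domain of $Q_\lambda$ embeds compactly in $L^2(w_\lambda)$. If $\Psi$ lies in this domain and solves $(H_\lambda-\mu)\Psi=F$ in the sense of forms, with $F$ smooth on $\overline B$, then $\Psi$ is smooth on $\overline B$. The $C^j$ norms of normalised eigenfunctions are bounded locally uniformly in $(\lambda,\mu)\in(0,\infty)\times\R$.
\end{lemma}
\begin{proof}
The scalar operator $\cA=-a^{ij}\partial_i\partial_j+2(\lambda+1)y\cdot\nabla$ is symmetric in $L^2(w_\lambda)$ and preserves the space $\Pi_n$ of polynomials of degree at most $n$. Its action on top-degree terms shows that it equals $n(n+2\lambda+1)$ on $\Pi_n\ominus\Pi_{n-1}$. Polynomials are dense, so the closure of $\cA$ is self-adjoint with compact resolvent.

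Choose a smooth orthonormal frame of $\Phi^*TM$ over $\overline B$. In this frame
\[
H_\lambda=\cA+b_iZ_i+b_0,\qquad Z_i=a^{ij}\partial_j,
\]
with smooth matrices $b_0,\dots,b_3$. Since $0\le(a^{ij})\le1$, we have $\|Z_if\|\le\|\cA^{1/2}f\|$. The form domain is therefore that of $\cA^{1/2}$, and the embedding is compact.

Let $\mathcal B^s$ consist of the functions whose $L^2(w_\lambda)$ distance from $\Pi_n$ is $O(n^{-s})$. These classes have the following properties.
\begin{enumerate}
\item[(i)] Multiplication by a smooth function preserves $\mathcal B^s$. Indeed, by Jackson's theorem a smooth function is uniformly within $O(n^{-s})$ of $\Pi_n$.
\item[(ii)] $Z_i\mathcal B^s\subset\mathcal B^{s-1}$ for $s>1$. To see this, write $f\in\mathcal B^s$ as a sum of polynomials $f_l\in\Pi_{2^l}$ with $\|f_l\|\lesssim2^{-ls}$. Then $Z_if_l\in\Pi_{2^l+1}$ and $\|Z_if_l\|\lesssim2^{-l(s-1)}$.
\item[(iii)] If $\cA f\in\mathcal B^s$, then $f\in\mathcal B^{s+2}$, by the formula for the eigenvalues.
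\item[(iv)] $\bigcap_s\mathcal B^s\subset C^\infty(\overline B)$. Indeed, Markov's inequality $\|\nabla p\|_\infty\lesssim n^2\|p\|_\infty$ on $\Pi_n$ shows that $|p|\ge\frac12\|p\|_\infty$ on a set of weighted measure at least $cn^{-C}$. Hence $\|p\|_{C^j}\lesssim n^{C_j}\|p\|_{L^2(w_\lambda)}$, and $\sum f_l$ converges in every $C^j$.
\end{enumerate}
The equation gives $\cA\Psi\in L^2(w_\lambda)$, so $\Psi\in\mathcal B^2$. If $\Psi\in\mathcal B^s$ with $s\ge2$, then $\cA\Psi\in\mathcal B^{s-1}$ and so $\Psi\in\mathcal B^{s+1}$. Thus $\Psi$ is smooth. All constants are locally uniform in $(\lambda,\mu)$.
\end{proof}

\begin{proposition}\label{prop:count}
For every $\lambda_0>0$ we have $\sum_{\lambda>\lambda_0}\dim\ker H_\lambda\ge\ind Q_{\lambda_0}$.
\end{proposition}
\begin{proof}
Let $\mu_1(\lambda)\le\mu_2(\lambda)\le\dots$ be the eigenvalues of $Q_\lambda$. The min-max formula with smooth test sections shows that $\mu_j$ is upper semicontinuous. If $\lambda_l\to\lambda>0$, then by Lemma~\ref{lem:reg} the first $j$ orthonormal eigenfunctions converge in $C^1$ along a subsequence. Using their limits as test sections gives lower semicontinuity.

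For large $\lambda$, the form $Q_\lambda$ is positive by \eqref{eq:Q}. Hence each $\mu_j$ with $j\le\ind Q_{\lambda_0}$ has a zero in $(\lambda_0,\infty)$. The number of $\mu_j$ that vanish at a given $\lambda$ equals $\dim\ker H_\lambda$, by Lemma~\ref{lem:reg}.
\end{proof}

\section{The limit of vanishing growth rate}\label{sec:zero}
\subsection{A quadratic form on the neutral modes}
For every continuous function $g$ on $\overline B$,
\begin{equation}\label{eq:conc}
\lim_{\lambda\to0}2\lambda\int_Bg\,w_\lambda\,dy=\int_{S^2}g .
\end{equation}
Let $\cN=\ker H_0$. For $K\in\cN$ we have $H_\lambda K=\lambda\big((\lambda+1)K+2y\cdot DK\big)$. Consequently, for every smooth section $\Psi$,
\begin{equation}\label{eq:q}
\lim_{\lambda\to0}2Q_\lambda(K,\Psi)=\int_{S^2}\langle K+2D_rK,\Psi\rangle=:q(K,\Psi).
\end{equation}
As a limit of symmetric forms, $q$ is symmetric on $\cN$. We write $\ind q$ for its negative index there.

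\begin{lemma}\label{lem:sum}
$N(\Phi)\ge\ind\gamma+\ind q$.
\end{lemma}
\begin{proof}
Extend a basis of the negative eigenspaces of $J$ smoothly to $\overline B$, and let $E$ be the span of the extensions. Let $\cN_-\subset\cN$ be a finite-dimensional subspace on which $q$ is negative definite. For $\Psi\in E$ and $K\in\cN_-$, equations \eqref{eq:bdry}, \eqref{eq:conc} and \eqref{eq:q} give
\[
\lim_{\lambda\to0}2Q_\lambda(\sqrt\lambda\,\Psi+K)=\int_{S^2}\langle J\Psi,\Psi\rangle+q(K),
\]
because the mixed term is $O(\sqrt\lambda)$. The limit is negative definite on $E\times\cN_-$. Hence $\ind Q_\lambda\ge\dim E+\dim\cN_-$ for small $\lambda$, and Proposition~\ref{prop:count} applies.
\end{proof}

\begin{lemma}\label{lem:dir}
Suppose that $\ker H_2=0$. Then restriction to $S^2$ is an isomorphism $\cN\to\ker J$. If $K\in\cN$ satisfies $q(K,K')=0$ for all $K'\in\cN$, then \eqref{eq:lin} has a smooth solution $\tau K+K_1$.
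\end{lemma}
\begin{proof}
A smooth section that vanishes on $S^2$ is $1-r^2$ times a smooth section. Injectivity therefore follows from \eqref{eq:bdry}.

By Lemma~\ref{lem:reg} and the Fredholm alternative, $H_2$ is bijective on smooth sections. Let $F$ be smooth and suppose that $J\psi=F|_{S^2}$. Extend $\psi$ smoothly to $\overline B$. By \eqref{eq:bdry}, $F-H_0\psi=(1-r^2)F_1$ with $F_1$ smooth, and
\[
\Psi=\psi+(1-r^2)H_2^{-1}F_1
\]
solves $H_0\Psi=F$ with boundary value $\psi$. Taking $F=0$ gives surjectivity.

The condition on $K$ now says that $F=-(K+2y\cdot DK)$ is orthogonal to $\ker J$ on $S^2$. So $J\psi=F|_{S^2}$ is solvable, and hence so is $H_0K_1=F$. This is equation \eqref{eq:lin} for $\tau K+K_1$.
\end{proof}

\subsection{The modes generated by the Lorentz group}
The Lorentz algebra $\mathfrak g$ acts on $\overline B$ by the vector fields
\[
Y=Y_{\rm rot}+Y_{\rm b},\qquad Y_{\rm rot}=c\times y,\quad Y_{\rm b}=b-(b\cdot y)y,\qquad b,c\in\R^3 .
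\]
They restrict to the conformal vector fields of $S^2$. Rotation by a right angle in $TS^2$, which we denote by $i$, exchanges the rotation fields with the boost fields and defines a complex structure on $\mathfrak g$. Put $K_Y=d\Phi(Y)\in\cN$. The map $Y\mapsto K_Y$ is injective, because $d\gamma$ is injective on an open set.

\begin{lemma}\label{lem:lorentz}
We have $q(K_{iY})=-q(K_Y)$ for all $Y\in\mathfrak g$, and $q(K_Y)$ does not vanish identically.
\end{lemma}
\begin{proof}
In polar coordinates, $Y_{\rm b}=(1-r^2)(b\cdot\omega)\partial_r+r^{-1}\nabla_{S^2}(b\cdot\omega)$, and $Y_{\rm rot}$ commutes with $\partial_r$. Since $\operatorname{div}_{S^2}Y=-2b\cdot\omega$, at $r=1$ we have
\[
[\partial_r,Y]=(\operatorname{div}_{S^2}Y)\,\partial_r-Y_{\rm b}.
\]
With $\nu=\partial_r\Phi|_{S^2}$, this gives $D_rK_Y=D_Y\nu+(\operatorname{div}_{S^2}Y)\nu-d\gamma(Y_{\rm b})$ on $S^2$. We insert this in \eqref{eq:q} and integrate by parts:
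\[
q(K_Y)=\int_{S^2}\big(|d\gamma(Y_{\rm rot})|^2-|d\gamma(Y_{\rm b})|^2\big)-2\int_{S^2}\big\langle\nu,\,D_Y(d\gamma(Y))\big\rangle .
\]
The first integral changes sign under $Y\mapsto iY$, because $\gamma$ is weakly conformal. In the second,
\[
D_Y(d\gamma(Y))=\nabla d\gamma(Y,Y)+d\gamma(\nabla_YY).
\]
Harmonicity gives $\nabla d\gamma(iY,iY)=-\nabla d\gamma(Y,Y)$. Since $Y$ is conformal, $\nabla Y$ commutes with $i$, and so $\nabla_{iY}(iY)=-\nabla_YY$. This proves the first assertion.

The standard boosts are the fields $Z_l=a^{lj}\partial_j$, and the standard rotations are $\Omega_l=e_l\times y$. One checks that
\[
\sum_{l=1}^3\big(|K_{Z_l}|^2-|K_{\Omega_l}|^2\big)=(1-r^2)\,a^{jl}\langle\partial_j\Phi,\partial_l\Phi\rangle .
\]
Since $q(K)=\int_{S^2}(1+\partial_r)|K|^2$, it follows that
\[
\sum_{l=1}^3\big(q(K_{Z_l})-q(K_{\Omega_l})\big)=-2\int_{S^2}|d\gamma|^2\ne0 .\qedhere
\]
\end{proof}

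\subsection{Proof of Theorem~\ref{thm:index}}
By Lemma~\ref{lem:lorentz}, the positive and negative indices of $q$ on the six-dimensional space $\{K_Y\}$ are equal and non-zero. Thus $\ind q\ge1$, and $q\le0$ on some three-dimensional subspace. Lemma~\ref{lem:sum} gives $N(\Phi)\ge\ind\gamma+1$.

Under the two additional hypotheses, Lemma~\ref{lem:dir} shows that $q$ is non-degenerate on the finite-dimensional space $\cN$. A subspace on which $q\le0$ meets a maximal positive definite subspace trivially, so its dimension is at most $\ind q$. Hence $\ind q\ge3$ and $N(\Phi)\ge\ind\gamma+3$.

A linearly stable profile satisfies both hypotheses and has $N(\Phi)\le4$. Therefore $\ind\gamma\le1$.

For $M=S^n$ we use the classical conformal test fields $V_b=b-(b\cdot\gamma)\gamma$, $b\in\R^{n+1}$. Since $\gamma$ is harmonic and weakly conformal,
\[
JV_b=2d\gamma(\nabla(b\cdot\gamma))-|d\gamma|^2V_b=-|d\gamma|^2V_b^\perp,
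\]
where $V_b^\perp$ is the component normal to $\gamma$. Let $b$ range over the normal space at one immersed point. The second variation is negative definite on these fields, so $\ind\gamma\ge n-2$. For $n\ge4$ this excludes linear stability. \qed

\section{Profiles with values in the three-sphere}\label{sec:one}
\subsection{Degree one}
\begin{proposition}\label{prop:one}
A profile of degree one either has a real growth rate $\lambda>1$ or is equivalent to $\Phi_0$.
\end{proposition}
\begin{proof}
Assume that there is no growth rate $\lambda>1$. Growth rates are invariant under equivalence, so by (H1) we may assume $\gamma(\omega)=(\omega,0)$.

\medskip\noindent\textbf{Symmetry.}
Let $A\in\mathrm{so}(3)$ act on the first three coordinates of $\R^4$. The section $d\Phi(Ay)-A\Phi$ lies in $\cN$ and vanishes on $S^2$. By Lemma~\ref{lem:dir} it is zero. Hence $\Phi$ is $SO(3)$-equivariant, that is,
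\[
\Phi=(\omega\sin f(r),\,\cos f(r)),\qquad f''+\frac2rf'=\frac{\sin2f}{r^2(1-r^2)},\qquad\sin f(1)=1 .
\]
After a reflection in the fourth coordinate, $f$ is smooth and odd. Such a solution is determined by $\alpha=f'(0)$, as one sees from the corresponding Volterra equation. In particular $\alpha\ne0$. The identity
\[
\big(\tfrac12r^2(1-r^2)f'^2-\sin^2f\big)'=-rf'^2
\]
shows that $\sin f\ne0$ on $(0,1]$. Thus $0<f<\pi$ there, $\alpha>0$ and $f(1)=\pi/2$.

\medskip\noindent\textbf{Monotonicity.}
By Proposition~\ref{prop:count}, $Q_1\ge0$. Suppose that $f'(r_0)=0$ with $0<r_0<1$. Then $f''(r_0)\ne0$, since otherwise $f$ would be constant. Let $\Psi$ equal the translation mode $y\cdot\nabla\Phi$ for $r\le r_0$ and zero for $r>r_0$. This section lies in the form domain, and $Q_1(\Psi)=0$. As $Q_1\ge0$, it solves $H_1\Psi=0$ in the sense of forms. But it is not $C^1$, contradicting Lemma~\ref{lem:reg}. Hence $f'>0$ and $0<f<\pi/2$ on $(0,1)$.

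\medskip\noindent\textbf{Identification.}
Define
\[
g_+=r(1+r)f'-1+\cos f-\sin f,\qquad g_-=-r(1-r)f'-1+\cos f+\sin f .
\]
The equation for $f$ gives
\[
g_+'=\frac{1+\cos f+\sin f}{r(1-r)}\,g_-,\qquad g_-'=\frac{1+\cos f-\sin f}{r(1+r)}\,g_+ .
\]
Both coefficients are positive on $(0,1)$, and $g_\pm=\alpha(1-\alpha/2)r^2+O(r^3)$. If $\alpha\ne2$, then $g_+$ and $g_-$ have the same sign and increase in absolute value. This contradicts $g_-(1)=0$. Hence $\alpha=2$ and $f=2\arctan r$, which is the profile $\Phi_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\Phi$ be a profile of degree $k$ for which (A) fails. Then $N(\Phi)\le4$ and there is no growth rate $\lambda>1$. If $k=1$, Proposition~\ref{prop:one} shows that $\Phi$ is equivalent to $\Phi_0$.

If $k\ge2$, Theorem~\ref{thm:index} and (H3) give $4\ge N(\Phi)\ge k+2$, so $k=2$. Since $\ind\gamma+3>4$ and $\ker H_2=0$, Theorem~\ref{thm:index} also yields a solution $\tau K+K_1$ with $K\ne0$. By Lemma~\ref{lem:dir} and (H2), $\dim\cN\ge13$, while the symmetries account for at most $12$ dimensions. Thus (B) holds.

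Each of (A) and (B) excludes both mode stability and linear stability. \qed

\section{Generic self-similar blow-up}\label{sec:generic}
\subsection{The time-one map}
The rescaled solution \eqref{eq:U} satisfies
\begin{equation}\label{eq:sys}
\begin{aligned}
\partial_\tau U_1&=-y\cdot\nabla U_1+U_2,\\
\partial_\tau U_2&=\Delta U_1-y\cdot\nabla U_2-U_2+(|\nabla U_1|^2-|U_2|^2)U_1 .
\end{aligned}
\end{equation}
We regard this as an equation in $\cX^m=H^m\times H^{m-1}(B;\R^4)$, $m\ge4$, with norm $\|\cdot\|_m$. Its linear part is the free wave equation in a cone, and its nonlinearity is a continuous polynomial on $\cX^m$. Hence the solution maps are smooth on their open domains of definition. Let $\mathbf F$ be the time-one map, and for a profile $\Phi$ let $\mathbf S=D\mathbf F(\bPhi)$.

\begin{lemma}\label{lem:ess}
For large $m$, the essential spectral radius of $\mathbf S$ on $\cX^m$ is less than one. A smooth solution of \eqref{eq:sys} that is bounded in $C^2\times C^1$ is bounded in every $\cX^m$.
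\end{lemma}
\begin{proof}
Put $E_m(v)=\sum_{|\beta|=m-1}\big(\|\nabla\partial^\beta v_1\|_{L^2}^2+\|\partial^\beta v_2\|_{L^2}^2\big)$. For free waves, the energy inequality in the cone reads $E_m'\le(3-2m)E_m$.

Now apply $\partial^\beta$ to the remaining terms of the linearised system. The coefficients of the highest derivatives are bounded independently of $m$. Therefore
\begin{equation}\label{eq:energy}
E_m'\le(C-2m)E_m+C_mE_m^{1/2}\|v\|_{m-1},
\end{equation}
with $C$ independent of $m$. For large $m$ this gives
\[
\|\mathbf S^nv\|_m\le C_me^{-n}\|v\|_m+C_{m,n}\|v\|_{m-1}.
\]
The embedding $\cX^m\subset\cX^{m-1}$ is compact. By Hennion's theorem~\cite{Hen}, such an estimate bounds the essential spectral radius by $e^{-1}$.

For a solution $U$ bounded in $C^2\times C^1$, the Moser estimates give \eqref{eq:energy} with $v=U$. Interpolation gives $\|U\|_{m-1}\le\eta E_m^{1/2}+C_{m,\eta}$ for any $\eta>0$. Hence $E_m$ is bounded for all large $m$.
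\end{proof}

By interpolation, convergence to a profile therefore holds in every $\cX^m$. A rate $e^{-\varepsilon\tau}$ yields the rate $e^{-\varepsilon\tau/2}$ in every $\cX^m$.

Fix a profile $\Phi$ that is not equivalent to $\Phi_0$, and fix $m$ as in Lemma~\ref{lem:ess}. A solution $\xi$ of \eqref{eq:lin} gives the solution $(\xi,\partial_\tau\xi+y\cdot\nabla\xi)$ of the linearisation of \eqref{eq:sys}. Let $z_0,\dots,z_3$ be the initial values obtained from the translation modes $y\cdot\nabla\Phi$ and $\partial_i\Phi$, so that $\mathbf Sz_j=ez_j$.

These four vectors are independent. Otherwise the self-similar wave map would be invariant under translation in some direction. If this direction were causal, following it to the past and using scale invariance would show that $\Phi$ is constant. If it were spacelike, an equivalent profile would be independent of $y_3$, and its trace would have degree zero.

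We choose a fifth vector $z_4$ and a subspace $\cY$ as follows. In both cases $\kappa$ exceeds the essential spectral radius, the circle of radius $\kappa$ avoids the spectrum of $\mathbf S$, and $P_<$, $P_>$ are the spectral projections for its inside and outside.
\begin{itemize}
\item \textbf{Case 1: $\Phi$ satisfies (A).} Let $z_4$ come from the additional mode. Take $1<\kappa<\min(e,e^\lambda)$ and $\cY=\operatorname{ran}P_<$.
\item \textbf{Case 2: $\Phi$ is exceptional.} Let $z_4$ come from $\tau K+K_1$, so that $(\mathbf S-1)^2z_4=0\ne(\mathbf S-1)z_4$. Given $\theta\in(0,1)$, take $\theta<\kappa<1$ and $\cY=\operatorname{ran}P_<\oplus\ker(\mathbf S-1)$.
\end{itemize}
In both cases $\cY$ is closed and $z_0,\dots,z_4$ are independent modulo $\cY$. Hence, for some $c_0>0$,
\begin{equation}\label{eq:transv}
\dist\Big(\sum_{j=0}^4\zeta_jz_j,\ \cY\Big)\ge c_0|\zeta|\qquad(\zeta\in\R^5).
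\end{equation}

An orbit $(V_n)_{n\ge0}$ of $\mathbf F$ is \emph{trapped} if $\|V_n-\bPhi\|_{m+1}\le\delta$ for all $n$. In Case 2 we also require that it has a limit $V_\infty$ with $\|V_n-V_\infty\|_m\le\delta\theta^n$. The small number $\delta$ and all constants below depend only on the choices just made. Norms and distances are those of $\cX^m$.

\begin{lemma}\label{lem:cone}
The difference $(d_n)$ of two trapped orbits satisfies $\dist(d_0,\cY)\le C\delta\|d_0\|$.
\end{lemma}
\begin{proof}
Write $[v]=\sup_n\kappa^{-n}\|v_n\|$. If $v_{n+1}=\mathbf Sv_n+g_n$ and $[v]<\infty$, then
\[
P_<v_n=\mathbf S^nP_<v_0+\sum_{j<n}\mathbf S^{n-1-j}P_<g_j,\qquad P_>v_n=-\sum_{j\ge n}\mathbf S^{n-1-j}P_>g_j .
\]
It follows that
\begin{equation}\label{eq:LP}
[v]\le C(\|v_0\|+[g]),\qquad\|P_>v_0\|\le C[g].
\end{equation}
We have $d_{n+1}=M_nd_n$, where $M_n$ is the average of $D\mathbf F$ over the segment joining the two orbits. In particular $\|M_n-\mathbf S\|\le C\delta$.

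In Case 1, apply \eqref{eq:LP} with $v=d$. Then $[g]\le C\delta[d]$, so $[d]\le C\|d_0\|$ and $\|P_>d_0\|\le C\delta\|d_0\|$.

In Case 2 we also have $M_\infty d_\infty=d_\infty$ and $\|M_n-M_\infty\|\le C\delta\theta^n$. Apply \eqref{eq:LP} with $v_n=d_n-d_\infty$ and
\[
g_n=(M_n-\mathbf S)v_n+(M_n-M_\infty)d_\infty .
\]
This gives $\|P_>v_0\|\le C\delta(\|d_0\|+\|d_\infty\|)$. Moreover, $\|(\mathbf S-1)d_\infty\|\le C\delta\|d_\infty\|$ and $\mathbf S-1$ is Fredholm. So $d_\infty$ lies within $C\delta\|d_\infty\|$ of some $h\in\ker(\mathbf S-1)$. Since $P_>h=h$,
\[
\|P_>d_0-h\|\le C\delta(\|d_0\|+\|d_\infty\|).
\]
For small $\delta$ this implies first $\|d_\infty\|\le C\|d_0\|$, and then the assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:generic}}
For an integer $L\ge0$, let $\cP$ be the set of pairs $(f,p)$, with $f\in\cD$ and $p=(T,X)$, such that the solution is smooth on the cone of $p$ and $(U(L+n))_{n\ge0}$ is trapped.

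\begin{claim*}
If $\delta$ is small enough, independently of $L$, then the projection of $\cP$ to $\cD$ is meagre.
\end{claim*}

By the Lindel\"of property it suffices to work near one point $(f_0,p_0)\in\cP$. Near this point, $\Gamma(f,p)=U(L)\in\cX^m$ is well-defined and continuous. We show that varying $p$ and $f$ moves $\Gamma$ in approximately the five directions $z_j$.

\medskip\noindent\textbf{Varying the blow-up point.}
Put $\sigma=e^L/T_0$ and $\eta=e^{-L}$. Differentiating \eqref{eq:U} at $(f_0,p_0)$ gives $\partial_X\Gamma=\sigma\nabla U$ and
\[
\sigma^{-1}\partial_T\Gamma=(1-\eta)\big(U_2,\ \Delta U_1+(|\nabla U_1|^2-|U_2|^2)U_1\big)+\eta\big(y\cdot\nabla U_1,\ U_2+y\cdot\nabla U_2\big),
\]
with $U=U(L)$. For $U=\bPhi$, both pairs on the right equal $z_0$, and $\partial_iU=z_i$. Since $\|U(L)-\bPhi\|_{m+1}\le\delta$, we obtain $\sigma^{-1}\partial_p\Gamma=(z_0,\dots,z_3)+O(\delta)$.

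\medskip\noindent\textbf{Varying the data.}
Every variation $(v_1,v_2)$ of a $TS^3$-valued function $(F,G)$ can be written as $(AF,\,AG+A'F)$ with $\mathrm{so}(4)$-valued functions $A,A'$. Indeed, take $A=v_1\wedge F$ and $A'=(v_2-AG)\wedge F$, where $v\wedge F=vF^T-Fv^T$.

Write $z_4$ in this way at $\bPhi$, and apply the same matrices to $U(L)$. The result is a smooth variation $z_4'=z_4+O(\delta)$ of $U(L)$.

Up to the time $\tau=L$, the wave maps equation linearised about the solution with data $f_0$ is, in an orthonormal frame, a linear wave system with smooth coefficients on a compact truncated cone. Extend the coefficients and the final data $z_4'$ smoothly beyond the cone, and solve backwards. This yields a smooth variation of $f_0$ on the base of the cone which evolves to $z_4'$. Represent it by matrices $A,A'$, extended to $\R^3$ with compact support. For $f=(F,G)$ put
\[
f^s=\big(e^{sA}F,\ e^{sA}(G+sA'F)\big)\in\cD .
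\]
Then $\partial_s\Gamma(f_0^s,p_0)|_{s=0}=z_4'$.

\medskip\noindent\textbf{Proof of the claim.}
The derivatives of $\Gamma(f^s,p)$ in $(s,p)$ are continuous in $(f,s,p)$. Hence there are an open neighbourhood $\mathcal O$ of $f_0$ and a closed ball $\mathcal O'$ around $p_0$ such that
\begin{equation}\label{eq:expand}
d:=\Gamma(f^s,p)-\Gamma(f,p')=\sum_{j=0}^4\zeta_jz_j+O(\delta|\zeta|),\qquad\zeta=(\sigma(p-p'),\,s),
\end{equation}
for $f\in\mathcal O$, $p,p'\in\mathcal O'$ and small $s$.

Suppose that the projection of $\cP\cap(\mathcal O\times\mathcal O')$ is dense in a non-empty open subset of $\mathcal O$. Choose $f$ and a small $s\ne0$ such that $f$ and $f^s$ both lie in that subset. Approximate both by elements of the projection, and pass to a subsequence along which the associated points in $\mathcal O'$ converge to $p'$ and $p$. Lemma~\ref{lem:cone} and the continuity of $\Gamma$ give $\dist(d,\cY)\le C\delta\|d\|$. With \eqref{eq:transv} and \eqref{eq:expand}, this yields $c_0|\zeta|\le C\delta|\zeta|$. For small $\delta$ this is impossible, since $s\neq0$. The projection of $\cP\cap(\mathcal O\times\mathcal O')$ is therefore nowhere dense, and the claim follows.

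\medskip\noindent\textbf{Conclusion.}
By separability of $C^\infty(\overline B)$, the profiles satisfying (A) are covered by countably many neighbourhoods
\[
\{\Phi':\|\bPhi'-\bPhi\|_{m+1}<\delta/2\},
\]
each with its own $\Phi$, $m$ and $\delta$ from Case 1. For every rational $\theta\in(0,1)$, cover the exceptional profiles in the same way, using Case 2. Let $\mathcal M$ be the union of the meagre sets in the claim, over all these choices and all $L$.

If a solution blows up with a profile satisfying (A), then its orbit is eventually trapped for one of the choices in Case 1. If it blows up with an exceptional profile at the rate $e^{-\varepsilon\tau}$, then its orbit is eventually trapped for one of the choices in Case 2 with $\theta>e^{-\varepsilon/2}$. In either case its data lie in $\mathcal M$. Theorem~\ref{thm:generic} now follows from Theorem~\ref{thm:main}. \qed

\section{Profiles with prescribed trace}\label{sec:exist}
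We prove Theorem~\ref{thm:exist}. Equip $B$ with the hyperbolic metric whose inverse is $(1-r^2)a^{ij}$. Then \eqref{eq:profile} is the harmonic map equation. In this section $\nabla$, $\Delta$ and integrals refer to this metric, and $\varrho=\operatorname{artanh}r$ is the distance from the origin.

Extend the given harmonic map $\gamma$ to be constant along rays. The extension lies in $H^1_{\rm loc}$ and is a weak solution of
\[
-\Delta\gamma=h\gamma,\qquad h=|\nabla\gamma|^2\lesssim\sinh^{-2}\varrho .
\]

\medskip\noindent\textbf{Minimisation.}
Consider
\[
\mathcal F(W)=\int|\nabla W|^2-h|W|^2,\qquad W\in H^1(\mathbb H^3;\R^4),\quad|\gamma+W|=1 .
\]
The function $W=0$ is admissible. We have $|W|\le2$ and the Poincar\'e inequality $\int|W|^2\le\int|\nabla W|^2$. Moreover, $h$ is locally integrable and tends to zero at infinity. So $\mathcal F$ is coercive and weakly lower semicontinuous, and it has a minimiser $W$.

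Let $\Phi=\gamma+W$. The equation for $\gamma$ and the identity $2\gamma\cdot W=-|W|^2$ show that a compactly supported change of $\Phi$ alters $\mathcal F$ and $\int|\nabla\Phi|^2$ by the same amount. Thus $\Phi$ is locally energy minimising. Minimising maps from a three-manifold to $S^3$ are smooth, by Schoen and Uhlenbeck~\cite{SU2}. The energy on unit balls tends to zero at infinity. The small-energy gradient estimate \cite{SU1} and $W\in L^2$ therefore give $|W|+|\nabla W|\to0$.

\medskip\noindent\textbf{Decay.}
Since $\Delta e^{-3\varrho/2}\le-\frac34e^{-3\varrho/2}$, the maximum principle shows that for scalar functions near infinity,
\begin{equation}\label{eq:barrier}
g\to0\quad\text{and}\quad\Delta g\ge-Ce^{-3\varrho/2}\qquad\Longrightarrow\qquad g\le C'e^{-3\varrho/2}.
\end{equation}
Away from the origin,
\begin{equation}\label{eq:W}
-\Delta W=|\nabla\Phi|^2\Phi-h\gamma=hW+(2\nabla\gamma\cdot\nabla W+|\nabla W|^2)(\gamma+W).
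\end{equation}
Where $|W|\le1$, this gives $\Delta|W|^2=2|\nabla W|^2-(|\nabla\Phi|^2+h)|W|^2\ge-3h$. By \eqref{eq:barrier} and interior elliptic estimates, $|W|+|\nabla W|\lesssim e^{-3\varrho/4}$. Then \eqref{eq:W} gives $|\Delta W|\lesssim e^{-3\varrho/2}$. Applying \eqref{eq:barrier} to the components of $\pm W$, we obtain the case $\beta=0$ of
\begin{equation}\label{eq:decay}
|\Omega^\beta W|+|\nabla\Omega^\beta W|\lesssim_\beta e^{-3\varrho/2}\qquad(\varrho\ge1),
\end{equation}
where $\Omega^\beta$ is any product of rotation fields.

The general case follows by induction. Rotation fields have length $O(e^\varrho)$, so the previous step gives $|V|\lesssim e^{-\varrho/2}$ for $V=\Omega^\beta W$. They are Killing fields, so differentiating \eqref{eq:W} gives
\[
|\Delta V|\lesssim e^{-\varrho}(|V|+|\nabla V|)+e^{-2\varrho}.
\]
Interior estimates yield $|\nabla V|\lesssim e^{-\varrho/2}$, and hence $|\Delta V|\lesssim e^{-3\varrho/2}$. Now \eqref{eq:barrier} and interior estimates give \eqref{eq:decay}.

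\medskip\noindent\textbf{Smoothness at the light cone.}
In the variable $r$, the estimate \eqref{eq:decay} says that $W=O((1-r)^{3/4})$ and $\partial_rW=O((1-r)^{-1/4})$, together with all angular derivatives. The profile equation reads
\[
\partial_r(r^2\partial_rW)=-r^2|\partial_rW|^2\Phi-\frac{\Delta_{S^2}\Phi+|\nabla_{S^2}\Phi|^2\Phi}{1-r^2}.
\]
The numerator is a polynomial in $W$ and its angular derivatives. It has no constant term, because $\gamma$ is harmonic. The right side is thus $O((1-r)^{-1/2})$ with all angular derivatives, and so $W\in C^1([\frac12,1];C^\infty(S^2))$ with $W|_{r=1}=0$.

If $W$ is $C^j$ in this sense, then the numerator is $C^j$ and vanishes at $r=1$. The right side is then $C^{j-1}$, so $W$ is $C^{j+1}$. Hence $\Phi\in C^\infty(\overline B;S^3)$, and its trace is $\gamma$. \qed

\end{document}
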